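# The Boltzmann equation with incoming boundary condition: global solutions and compressible Euler limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Boltzmann equation for cutoff Maxwell molecules, in a bounded convex domain with incoming boundary condition or in the torus. For all data of finite mass, energy and entropy we construct global renormalized solutions with the following property. Their relative entropy with respect to any Lipschitz solution of the full compressible Euler system is bounded by a constant times the sum of the Knudsen number and the relative entropy of the data. This justifies the compressible Euler limit before shocks, for flows of any amplitude. Nothing is assumed about higher moments, tails or local conservation laws of the kinetic solutions.

## 1. Introduction

A rarefied monatomic gas with Knudsen number $\epsilon>0$ is described by a density $F(t,x,v)\ge0$ which solves
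$$\partial_tF+v\cdot\nabla_xF=\tfrac1\epsilon Q(F,F),\qquad x\in\Omega,\ v\in\mathbb R^3.\tag{1.1}$$
Here $\Omega$ is the torus $\mathbb T^3$, or a bounded convex domain of $\mathbb R^3$ with smooth boundary. The initial datum is only required to satisfy
$$F|_{t=0}=F_0\ge0,\qquad \iint F_0(1+|v|^2+|\log F_0|)\,dv\,dx<\infty.\tag{1.2}$$

DiPerna and Lions [12, 13] constructed global renormalized solutions for such data. Mischler [26] treated reflecting walls, and Jiang and Zhang [21] treated incoming data.

Bardos, Golse and Levermore [3] proposed to derive fluid equations from these solutions. Their program has succeeded near a uniform equilibrium. It covers the Navier–Stokes–Fourier limit [18, 22], including the case of incoming data [21], and the incompressible Euler limit [24, 29]. It also covers the acoustic limit for fluctuations of size $O(\sqrt\epsilon)$ [17, 20].

The compressible Euler limit has remained outside this theory; see [16, 30]. It is known for analytic or smooth perturbative solutions [7, 19, 27], and for certain flows with shocks [9, 32]. The relative entropy method [10, 31] gives it for isentropic kinetic models [4] and, under assumptions on the kinetic solution, for the BGK model [1]. For (1.1) the method meets an energy flux which is cubic in $v$, while only quadratic moments are controlled.

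This paper proves the compressible Euler limit in the DiPerna–Lions framework for cutoff Maxwell molecules. We first specify the kernel, the boundary condition and the limit system.

### 1.1. Boltzmann collision kernels

We take
$$Q(F,F)=\iint(F'F'_*-FF_*)\,b\,d\omega\,dv_*=Q^+-\rho F,\qquad \rho=\int F\,dv,$$
with $v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\omega$. The kernel $b=b\big(\frac{v-v_*}{|v-v_*|}\cdot\omega\big)\ge0$ is bounded, and $\int_{\mathbb S^2}b\,d\omega=1$.

### 1.2. Incoming boundary condition

Let $\mathrm n$ be the outer normal. Put $\Sigma_\pm=\{x\in\partial\Omega,\ \pm v\cdot \mathrm n>0\}$, with measure $d\mu=|v\cdot\mathrm n|\,dv\,d\sigma_x$, and let $\gamma_\pm F$ be the traces. We prescribe
$$\gamma_-F=Z\ge0,\qquad\int_0^T\!\!\int_{\Sigma_-}Z(1+|v|^2+|\log Z|)\,d\mu\,dt<\infty\quad\text{for all }T.\tag{1.3}$$
On the torus all boundary terms are absent.

### 1.3. Compressible Euler limit

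Let $M=(2\pi)^{-3/2}e^{-|v|^2/2}$. For $U=(\rho,u,c)$ put $M_U=\rho c^{-3}M(\frac{v-u}c)$. The Euler system is
$$D_t\rho^E+\rho^E\operatorname{div}u^E=0,\qquad \rho^ED_tu^E+\nabla(\rho^E\theta)=0,\qquad D_t\theta+\tfrac23\theta\operatorname{div}u^E=0,\tag{1.4}$$
where $D_t=\partial_t+u^E\cdot\nabla$. With $\mathcal M=M_{(\rho^E,u^E,\sqrt\theta)}$, it says that $(\partial_t+v\cdot\nabla_x)\mathcal M$ is orthogonal to $1,v,|v|^2$.

## 2. Preliminaries and main results

We write $z=(t,x)$, $\hat v=(1,v)$, $X=\partial_t+v\cdot\nabla_x$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. We also put
$$h(F|G)=F\log(F/G)-F+G,\qquad [\![\,\cdot\,]\!]=\iiint\cdot\ b\,d\omega\,dv_*dv,\qquad \Delta g=g'+g'_*-g-g_* .$$
With $\Pi=FF_*$, the dissipation is $D=\frac14[\![(\Pi'-\Pi)\log(\Pi'/\Pi)]\!]$. Let $\phi=\sqrt F$, $m=\sqrt M$, $q=\phi'\phi'_*-\phi\phi_*$, and
$$\mathsf a=\iint q^2b\,d\omega\,dv_*,\qquad \mathsf s=\iint q\phi_*b\,d\omega\,dv_*.$$
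Then
$$Q=\mathsf a+2\phi\mathsf s,\qquad \mathsf s^2\le\rho\mathsf a,\qquad \int\mathsf a\,dv\le D,\qquad (\mathsf s+\rho\phi)^2\le\rho Q^+.\tag{2.1}$$

We use three classical facts.

* The operator $\mathsf Kg=\iint(g'+g'_*)M_*b\,d\omega\,dv_*$ is compact on $L^2(M)$ and has norm at most $1$ on functions of mean zero. Moreover $[\![MM_*(\Delta g)^2]\!]\ge c\|g^\perp\|_{L^2(M)}^2$, where $g^\perp$ is the part of $g$ orthogonal to $1,v,|v|^2$ [8].
* On a connected open set of points $z$, the solutions of $XP=0$ of the form $P=a_0(z)+a_1(z)\cdot v+a_2(z)|v|^2$ form the space $\mathcal P$ spanned by $1$, $v$, $x-tv$, $x\wedge v$, $|v|^2$, $v\cdot(x-tv)$, $|x-tv|^2$ [2, 8]. Where $a_2<0$, the function $e^P$ is called a *global Maxwellian*.
* A polynomial of bounded degree which is at most $\eta$ in modulus on a fixed fraction of a convex body is at most $C\eta$ on all of it (Remez inequality [6]).

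**Definition 2.1.** A function $0\le F\in C(\mathbb R_+;w\text{-}L^1)$ is a *renormalized solution* if $Q/(1+F)\in L^1_{loc}$ and $X\beta(F)=\epsilon^{-1}\beta'(F)Q$ for all $\beta\in C^1$ with $(1+y)\beta'(y)$ bounded. The data $\beta(F_0)$, $\beta(Z)$ and the trace $\beta(\gamma_+F)$ are understood through Green's formula.

Given $\mathcal M$, set
$$H(t)=\iint h(F|\mathcal M)(t)\,dv\,dx,\qquad B_\pm(T)=\int_0^T\!\!\int_{\Sigma_\pm}h(\gamma_\pm F|\mathcal M)\,d\mu\,dt.$$

**Theorem 2.2.** *For every $\epsilon>0$ and all data (1.2), (1.3), there is a global renormalized solution $F_\epsilon$ with the following property. Let $(\rho^E,u^E,\theta)$ be any Lipschitz solution of (1.4) on $[0,T^*]\times\overline\Omega$ with $\rho^E,\theta>0$. Then for all $T\le T^*$,*
$$H(T)+B_+(T)+\frac1\epsilon\int_0^T\!\!\int_\Omega D(F_\epsilon)\le C\big(H(0)+B_-(T)+\epsilon\big).\tag{2.2}$$
*The constant depends only on $b$, $\Omega$, $T^*$, the $W^{1,\infty}$ norm of the Euler solution and the lower bounds of $\rho^E,\theta$.*

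*In particular, if $H(0)+B_-(T^*)\to0$ as $\epsilon\to0$, then $F_\epsilon\to\mathcal M$ in $L^\infty(0,T^*;L^1(\langle v\rangle^2dv\,dx))$.*

**Remark 2.3.** On the torus, apply (2.2) to the Euler solutions with data $(1+\delta\rho_0,\delta u_0,1+\delta\theta_0)$, where $(\rho_0,u_0,\theta_0)$ is smooth. If $H(0)=o(\delta^2)$, this gives the acoustic limit in the whole range $\sqrt\epsilon\ll\delta\ll1$, which is not covered by [17, 20].

**Remark 2.4.** The solutions $F_\epsilon$ are limits of the approximation in Section 3, which does not depend on the Euler flow. The proof also applies to every solution of (1.1) with the qualitative bounds (3.2). We do not prove (2.2) for every renormalized solution; for non-uniqueness in the hard-sphere case see [28]. Hard spheres and flows with shocks are not treated. The constant comes from compactness and is not explicit.

We now describe the difficulty and the strategy. As in continuum thermodynamics [10, 14], we multiply the relative entropy by $\theta$. The cubic terms then cancel, but the entropy flux $vF\log F$ appears, and it is uncontrolled where $F$ is large. We therefore give the large values of $F$ a constant weight. Truncated entropies are used for the Euler system in [5].

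The truncation creates the term $\epsilon^{-1}\int Q\,\psi(\log F)$, with $\psi$ convex. This term has no sign. Near a local Maxwellian it is linear in the deviation from equilibrium, so Cauchy–Schwarz loses a factor $\epsilon^{-1/2}$. We show that it is nevertheless bounded by a small multiple of the entropy production.

Section 4 isolates the linear part. Section 5 proves a scale-invariant inequality of Korn type: the entropy production controls the variation of the local Maxwellian at the scale of the *local* mean free path. Section 6 uses it to integrate the linear part by parts. Korn inequalities entered kinetic theory in [11], and our comparison with a finite-dimensional family of rigid states follows the pattern of [15].

## 3. Estimates of the approximate system

Let $F_0^n=\min(F_0,n\langle v\rangle^{-8})+M/n$, and define $Z^n$ likewise. We keep the collision operator unchanged and remove gas where it is very dense:
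$$XF=\tfrac1\epsilon\big(Q(F,F)-\sigma F\big),\qquad \sigma=C_0(\rho-n)_+.\tag{3.1}$$

**Lemma 3.1.** *For $C_0=C_0(b)$ large, (3.1) with data $F_0^n,Z^n$ has a global solution $F^n$. On each bounded time interval, with constants depending on $n$ and $\epsilon$,*
$$cM\le F^n\le C\langle v\rangle^{-8}.\tag{3.2}$$

*Proof.* Let $\|F\|=\sup\langle v\rangle^8|F|$. We claim that $\langle v\rangle^8Q^+\le C_*\rho\|F\|$. Carleman's formula gives
$$Q^+(v)\le C\int\frac{F(v'_*)}{|v-v'_*|}\int_{v'-v\perp v'_*-v}\frac{F(v')}{|v'-v'_*|}\,dv'\,dv'_*,$$
and the right side is symmetric in $v',v'_*$. Assume $|v'|\ge|v'_*|$, so that $|v'|\ge|v|/\sqrt2$.

If $|v-v'_*|\ge\langle v\rangle/10$, the inner integral is at most $C\|F\|\langle v\rangle^{-7}$. Otherwise $\langle v'\rangle,\langle v'_*\rangle\gtrsim\langle v\rangle$, and by symmetry we may assume instead that $|v'-v|\le|v'_*-v|$. The inner integral is then at most $C\|F\|\langle v\rangle^{-8}|v-v'_*|$. The claim follows.

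Iteration along characteristics now gives local solutions. With $C_0=2C_*$ we have
$$\epsilon X(\langle v\rangle^8F)\le\sigma(\|F\|-\langle v\rangle^8F)+2C_*n\|F\|.$$
So the norm grows at most exponentially. The lower bound follows because $\rho$ is bounded. ∎

By Jensen's inequality, $\int\sigma F\log(F/M)\,dv\ge\sigma\rho\log n$. The usual entropy identity therefore bounds the mass, energy, entropy, dissipation and outgoing entropy of $F^n$ uniformly in $n$. It also gives $\iint\sigma\rho\le C/\log n$, so the extra term in (3.1) tends to zero in $L^1$.

Under these bounds, the stability theorem of [12, 13, 23] gives a subsequence which converges to a renormalized solution $F_\epsilon$, weakly in $L^1$ at each time. The dissipation is lower semicontinuous along it. That theorem is stated without a source. A source tending to zero in $L^1$ only adds a term tending to zero in $L^1$ to each transport equation and Duhamel formula in its proof. The traces converge weakly to $Z$ and $\gamma_+F_\epsilon$, as in [21, §4.2] and [26].

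The relative entropies of the data converge, and the left side of (2.2) is lower semicontinuous. It thus suffices to prove (2.2) for $F=F^n$, uniformly in large $n$.

## 4. Estimates of the collision operator

In this section $F$ depends only on $v$. To *normalize* $F$ by $U$ means to replace it by $\rho^{-1}c^3F(u+cv)$. This divides $D$ by $\rho^2$.

Put $f=\phi-m$. Since $q=mm_*\Delta(f/m)+f'f'_*-ff_*$, the spectral gap gives
$$\|m(f/m)^\perp\|_2\le C(\sqrt D+\|f\|_2^2).\tag{4.1}$$

**Lemma 4.1.** *There is a Maxwellian $M_U$ with the same mass as $F$ such that, after normalization,*
$$\int_{|v|\le2}F\ge\tfrac14,\qquad\inf_{v_0}\int_{|v-v_0|\ge1/2}F\ge\tfrac14,\qquad\delta^2:=\|f\|_2^2\le CD.$$

*Proof.* Suppose first that $\phi$ is close in $L^2$ to the square root of a Maxwellian. Take the closest one. Then $f/m=(f/m)^\perp$, so (4.1) applies. Correcting the mass costs $O(\delta^2)$.

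Otherwise, normalize so that $\sup_{v_0}\int_{B(v_0,1)}F=\frac12$ and the supremum is attained at $0$. It remains to show that $D\ge c$. Suppose $D(F_k)\to0$. Then $F_k-Q^+(F_k,F_k)\to0$ in $L^1$.

A vague limit $\nu$ satisfies $\nu=Q^+(\nu,\nu)$. Indeed, the probability that a collision sends a particle into a fixed ball tends to zero as $(v,v_*)\to\infty$. Hence the mass of $\nu$, and the mass of each of its atoms, equals its own square. By the normalization, $\nu$ is a probability measure without atoms.

For $v_1\ne v_2$, the measure $Q^+(Q^+(\delta_{v_1},\delta_{v_2}),\delta_{v_3})$ has a density. This is because the two scattering directions determine the final velocity by an almost everywhere submersive map. The density depends continuously in $L^1$ on $(v_1,v_2,v_3)$. Thus $F_k$ converges in $L^1$.

The limit satisfies $\Pi'=\Pi$, so its Fourier transform is multiplicative on orthogonal vectors. By the Kac–Bernstein theorem it is a Maxwellian, a contradiction. ∎

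From now on $F$ is normalized by this $U$. Put $f^\sharp=\phi1_{\{F\ge4M\}}$, so that $\|f^\sharp\|_2\le2\delta$.

**Lemma 4.2.** *Let $\Lambda\ge4$. Let $A$ be either $\{|v|\ge\Lambda\}$, or a union of balls whose radii satisfy $\sum r_i^2\le1/\Lambda$. Then*
$$\int_{A\cap\{F\ge\Lambda M\}}F\le\frac{CD}{\log\Lambda}.$$

*Proof.* We have $\Pi\log\Lambda\le(\Pi-\Pi')\log(\Pi/\Pi')+\Lambda\Pi'$. Integrate this over $v\in A\cap\{F\ge\Lambda M\}$, with $|v_*|\le2$ in the first case and $|v-v_*|\ge\frac12$ in the second. Any collision produces such a pair with probability at most $C/\Lambda$. Since
$$\Pi'\le16MM_*+(f^{\sharp\prime})^2F'_*+F'(f^{\sharp\prime}_*)^2,$$
the term $\Lambda\Pi'$ contributes at most $C\delta^2$. ∎

**Proposition 4.3.** *Let $0\le\psi'\le1$ and $0\le\psi''\le a$. Put $\Psi=\psi(\log M)$ and $\mathsf R=\Psi^\perp$. Then*
$$\int Q\,\psi(\log F)\,dv\le2\int\mathsf R\,m\,\mathsf s\,dv+o_a(1)D,$$
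*where $o_a(1)\to0$ as $a\to0$, uniformly in $F$ and $\psi$.*

*Proof.* Write $y=\log F$ and $\Delta\psi=\Delta(\psi(y))$. The left side is $I=\frac12[\![\Pi\Delta\psi]\!]$. Let $\ell$ be the first term on the right. Since $|\mathsf R|\le Ca\langle v\rangle^4$,
$$|\ell|\le Ca\sqrt D,\qquad \ell=2[\![mfM_*\Delta\Psi]\!]+O(aD).\tag{4.2}$$

*Step 1: far from equilibrium.* Put
$$t=(\max(y',y'_*)-\max(y,y_*))_+,\qquad x=(\max(y',y'_*)-\min(y,y_*))_+.$$
Then
$$\Delta\psi\le(\Delta y)_++t\min(1,ax).\tag{4.3}$$
To see this, lower the smaller of $y',y'_*$ until $\Delta y\le0$. If $t=0$, convexity gives $\Delta\psi\le0$. If $t>0$, the larger value rises by $t$ and the smaller one falls by at least $t$.

Collisions within an angle $\eta$ of $0$ or $\pi$ contribute at most $C\eta^2$ to $[\![\Pi]\!]$. For the others, the change of variables $v\to v'$ gives $[\![F'F_*]\!]\le C\eta^{-2}$, and similarly for the other pairs. Hence
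$$[\![\Pi1_{x>\lambda}]\!]\le Ce^{-\lambda/2}.\tag{4.4}$$
Therefore $I=\frac12[\![1_{\Pi>\Pi'}(\Pi-\Pi')\Delta\psi]\!]\le Ca$. This proves the proposition when $D\ge\sqrt a$.

We may now argue along a sequence with $a\to0$, $\delta\to0$ and $\psi'(0)\to b_0$. Then $f^\sharp/\delta\rightharpoonup0$ in $L^2$. Fix $A\ge64$, and put $F_1=\min(F,AM)$, $F_2=F-F_1$, $f_1=\sqrt{F_1}-m$.

*Step 2: collisions within $F_1$.* We claim that
$$\tfrac12[\![F_1F_{1*}\Delta\psi]\!]\le2[\![mf_1M_*\Delta\Psi]\!]+o(\delta^2).\tag{4.5}$$
Apply (4.3) to $\log M$. In this case $t\le|v_*|^2/2$, and $t>0$ has probability at most $C|v_*|^2/|v-v_*|^2$. So $\iint M_*\Delta\Psi\,b\,d\omega\,dv_*\le Ca$. Since $F_1=M+2mf_1+f_1^2$, inequality (4.5) holds with $\Delta\Psi$ in place of $\Delta\psi$.

Let $\rho_1=\int F_1$ and $\tilde F=Q^+(F_1,F_1)/\rho_1$. The remainder is $\rho_1\int(\tilde F-F_1)(\psi(y)-\Psi)$. Write $F_1=M(1+\delta g)$ and $\tilde F=M(1+\delta\tilde g)$. Along a subsequence, $g\rightharpoonup g_\infty$ in $L^2(M)$ with $g_\infty$ of mean zero, and $\tilde g\to\mathsf Kg_\infty$ strongly.

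In particular, the set $\{\tilde F>AM\}$ has $M$-measure $o(\delta^2)$. Replacing $y$ by $\log F_1$ in the remainder therefore costs at most $C_A\int_{\tilde F>AM}m|f|=o(\delta^2)$.

By convexity, what is left is at most $\rho_1\int(\Upsilon(\tilde F)-\Upsilon(F_1))$, where $\Upsilon(G)=\int_M^G(\psi(\log r)-\Psi)\,dr$. We have $0\le\Upsilon(G)\le(G-M)^2/M$, and $\delta^{-2}\Upsilon(M(1+\delta r))\to\frac{b_0}2Mr^2$ locally uniformly. By strong convergence for $\tilde F$ and lower semicontinuity for $F_1$,
$$\limsup\delta^{-2}\int(\Upsilon(\tilde F)-\Upsilon(F_1))\le\tfrac{b_0}2(\|\mathsf Kg_\infty\|^2-\|g_\infty\|^2)\le0.$$

*Step 3: collisions involving $F_2$.* We claim that
$$[\![F_2F_*(\Delta\psi)_+]\!]=o(D).\tag{4.6}$$
We estimate the two terms of (4.3).

Consider the event $\{F>AM,\ \Delta y>0\}$. Its part where $F_*<M_*/4$ has $\Pi$-measure $O(\delta^4)$. On the rest, $F'\ge4M'$ or $F'_*\ge4M'_*$, and $\Pi\le\phi\phi_*\phi'\phi'_*$. So its $\Pi$-measure is at most
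$$[\![f^\sharp m_*(f^{\sharp\prime}m'_*+m'f^{\sharp\prime}_*)]\!]+O(\delta^3)=o(\delta^2),\tag{4.7}$$
by compactness of $\mathsf K$. For every $B>1$ we have $\Pi(\Delta y)_+\le\Pi\log B+(\Pi'-\Pi)\Delta y/(B-1)$. Hence the first term of (4.3) contributes $o(D)$.

For the second term, (4.4) gives $[\![F_2F_{2*}t]\!]\le C\delta^4\log(1/\delta)$. It remains to treat $F_2F_{1*}$. Carleman's formula shows that, for fixed $v$, the measure $m_*b\,d\omega\,dv_*$ gives each outgoing velocity $w$ a density at most
$$C|w-v|^{-1}\langle v\rangle^{-1}e^{-(w\cdot e)^2/8},\qquad e=\frac{w-v}{|w-v|}.$$
The $L^2$ norm of this density is at most $C/\langle v\rangle$.

Let $t_1$ and $t_2$ be the positive parts of $\max(y',y'_*)-y_*$ and $\max(y',y'_*)-y$. Then $t\le t_1$ and $tx=t_1t_2$. When $F\ge M$,
$$F_{1*}(t_1+t_1^2+m\,t_2^2)\le C_Am_*(\phi'+\phi'_*).$$
Thus $\iint F_{1*}t\min(1,ax)\,b\,d\omega\,dv_*\le C_A\min(\langle v\rangle^{-1},a/m)$. This tends to zero uniformly in $v$, and (4.6) follows.

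*Step 4: the negative part.* By (4.2), (4.5) and (4.6), it is enough to show that
$$2[\![m(f-f_1)M_*(\Delta\Psi)_-]\!]\le[\![F_2F_{1*}(\Delta\psi)_-]\!]+CA^{-1/2}\delta^2+o(\delta^2),$$
and then let $A\to\infty$. Note that $2m(f-f_1)\le A^{-1/2}F_2$.

Suppose that $F_*\ge M_*/4$, $F'<4M'$ and $F'_*<4M'_*$. Then $(\Delta\Psi)_-\le(\Delta\psi)_-+5$ and $M_*\le4F_{1*}$, which gives the bound. The event $F_*<M_*/4$ contributes $O(a\delta^2)$.

The remaining events contribute (4.7) with an extra weight $|\Delta\Psi|$. This weight is at most $|v_*|^2+|v'_*|^2$, and also at most $|v_*|^2+|v'|^2$. Its large values are absorbed by the two Gaussian factors in each term, so the contribution is again $o(\delta^2)$. ∎

## 5. Rigidity of local Maxwellians

In Sections 5 and 6 we take $\epsilon=1$. The present section uses no equation.

The point $z$ ranges over $\mathbb R^4$, or over the product of $\mathbb R$ with a flat torus of any size. In the latter case local constructions are made on the universal cover.

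We are given $F\ge0$ and Maxwellians $M_z=m_z^2=M_{U(z)}$ with the same density $\rho(z)$ as $F$. We assume, qualitatively, that $U$ takes values in a compact set and is constant outside a compact set.

The *depth* of a segment of a line $\ell=\{z+s\hat v\}$ is $\tau=\int\rho\,ds$. Let $\mathfrak m=\mathfrak m_\ell\,dx\,dv$ be a finite measure, decomposed along lines, of mass at most $\mathcal D$. We assume that
$$\rho(\phi-m_z)^2\le\mathfrak m,\qquad|\phi(z',v)-\phi(z,v)|^2\le(1+\tau)\,\mathfrak m_\ell([z,z']),\tag{5.1}$$
the second inequality on almost every line.

### 5.1. Frames and flights

The parameters $V=(\rho,u,c)$ form a group, with $VV'=(\rho\rho',u+cu',cc')$. Fix a left-invariant Riemannian distance $d$ for which $d(V,1)\le3$ implies $|\rho-1|,|u|,|c-1|\le\frac1{100}$.

A *frame* is a pair $g=(z,V)$. To work *in the frame $g$* means to use the coordinates $z'=(s,y)$ and $v$ given by
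$$(z+Vz',\,u+cv),\qquad Vz'=\rho^{-1}(s,su+cy),$$
and to divide $F$ by $\rho c^{-3}$. Then $U$ becomes $V^{-1}U$. The collision operator, depths and (5.1) are unchanged.

The measures $\mathfrak m$, $D\,dz$ and
$$dN=\rho^2dz$$
are all divided by $\varpi(g)=c^3\rho^{-2}$. The *frame of $z$* is $(z,U(z))$.

In a given frame, $B_R$ is the ball of radius $R$ in $\mathbb R^4$, and $\mathsf d=\min(1,d(U,1))$. A point is *near* if $\mathsf d<1$, and *far* otherwise. Under $\int dN$, the integrand is always computed in the frame of $z$. Set
$$\mathcal K=\int dN\int_{B_1}\mathsf d^4 .$$
This is finite by the qualitative assumptions.

**Theorem 5.1.** *$\mathcal K\le C\mathcal D$, with an absolute constant $C$.*

We first collect the basic estimates.

*Transfer.* Call a measure $\nu$ on frames *locally bounded* if $\nu(g\mathcal C)\le C_{\mathcal C}\varpi(g)$ for each compact set of frames $\mathcal C$. The measure $N$ is an example. For such $\nu$ and any measure $\nu'$, Fubini's theorem gives
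$$\int\frac{\nu'(g\mathcal C)}{\varpi(g)}\,d\nu(g)\le C_{\mathcal C}|\nu'|.\tag{5.2}$$

*Larger distances.* Let $\mathsf f_V(z)=(1-d(U(z),V))_+$, and let $dV$ be the left Haar measure. Then
$$\int\rho_V^2\sup_{|z'|\le R}\|\mathsf f_V(\cdot+Vz')-\mathsf f_V\|_{L^4}^4\,dV\le CR^4\mathcal K\qquad(R\ge1).\tag{5.3}$$
With an average over a small ball in place of the supremum, this follows from the definition of $\mathcal K$. The triangle inequality for translations then gives (5.3).

Conversely, $\min(1,d(U(z),U(z')))^4\le C\int_{d(V,U(z))\le2}|\mathsf f_V(z)-\mathsf f_V(z')|^4dV$. Hence
$$\int dN\int_{B_R}\mathsf d^4\le CR^8\mathcal K,\qquad\int dN\int_{|v|\le R}\int_{|s|\le A}\mathsf d(s\hat v)^4\le C_AR^7\mathcal K.\tag{5.4}$$

Call $(z,v)$ *$A$-long* if, in the frame of $z$, one of the segments $\{\pm s\hat v:0\le s\le4A\}$ has depth at most $A$. At least half of that segment is then far. So (5.4) also bounds the measure of the $A$-long pairs with $|v|\le R$.

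*The defect near a point.* In the frame of $z$, define $\mathfrak m_A(z)$ as the integral over $v$ of the sum of two terms. The first is the density of $\mathfrak m$ at $(0,v)$. The second is the $\mathfrak m_\ell$-measure of the points within depth $A$ of $0$. Integrating along lines gives $\int\mathfrak m_A\,dN\le C_A\mathcal D$. By (5.1),
$$\int\Big(\sup_{\tau\le A}|\phi(s\hat v,v)-m|^2+\int_{\tau\le A}\rho(s\hat v)\,|m_{s\hat v}-m|^2ds\Big)dv\le C_A\mathfrak m_A(z).\tag{5.5}$$

*Flights.* A *flight* is a triple $(z,v,z')$ with $z'=z+s\hat v$ and $s\in\mathbb R$. We give flights the measure
$$d\pi_A=\rho(z)\rho(z')M_z(v)1_{\tau\le A}\,dz\,dv\,ds.$$
Its marginal in $(z,v)$ is $2A\rho M_z$. By (5.5), we have $\frac12\le M_z(v)/M_{z'}(v)\le2$ outside a set of measure $C_A\mathcal D$. Outside this set, $\pi_A$ is therefore comparable with its image under the *reversal* $z\leftrightarrow z'$.

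A flight with $\rho(z')\le\rho(z)$ either has $|s|\rho(z)\le4A$, or starts from an $A$-long pair. So (5.4) and reversal give
$$\pi_A\{d(U(z),U(z'))\ge1\}\le C_A(\mathcal K+\mathcal D).$$

In the frame of $z$, put
$$\kappa_R(z)=\int M\min\Big(1,\int_{|s|\le R}(\rho1_{\rho>2})(s\hat v)\,ds\Big)dv.$$
Then $\int\kappa_R\,dN\le\pi_{2R+1}\{\rho(z')>2\rho(z)\}\le C_R(\mathcal K+\mathcal D)$. We may thus choose $c_R>0$ such that
$$e(z)=\sum_{R=1}^\infty c_R\Big(\int_{B_R}\mathsf d^4+\kappa_R+\min(1,\mathfrak m_R)\Big)\quad\text{satisfies}\quad e\le1,\quad\int e\,dN\le\mathcal K+\mathcal D.$$

### 5.2. Two geometric lemmas

Let $\mathsf P_v$ denote integration along lines of velocity $v$. For a nonnegative function $\nu$ on $\mathbb R^4$,
$$\int_{|v|\le1}\|\mathsf P_v\nu\|_2^2\,dv\le C\iint\frac{\nu(z)\nu(z')}{|z-z'|^3}\,dz\,dz'.\tag{5.6}$$
This is the usual energy estimate for projections [25].

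**Lemma 5.2.** *For all $R,\eta,e_0>0$,*
$$\int_{e\le e_0}|B_R\cap\{\mathsf d\ge\eta\}|\,dN\le C_{R,\eta}\big(\mathcal D+e_0^{1/4}(\mathcal K+\mathcal D)\big).$$

*Proof.* Work in the frame of $z$, with lines that meet $B_R$ and have $|v|\le1$. Fix $\eta'\ll\eta$ and $A=4R+6$. Call a line *clean* if at least half of its points $z_1$ with $0\le s\le1$ have the following properties:

* $\mathsf d(z_1)\le\eta'$;
* every point of the line in $B_R$ is within depth $A$ of $z_1$;
* $|\phi-m_{z_1}|\le\eta'$ at these points.

Let $\beta(z)$ be the measure of the other lines. By (5.2), (5.4), (5.5) and the bound on $\kappa$, we have $\int\beta\,dN\le C(\mathcal K+\mathcal D)$.

Split $B_R\cap\{\mathsf d\ge\eta\}$ into $E_1$, where at least half of the velocities give clean lines, and the rest $E_2$.

At a point $z'\in E_1$ we have $\rho\ge c$. By the Remez inequality, $|m_{z'}-m|\ge c_\eta$ for three quarters of the velocities. The second term in (5.5) then bounds $|E_1|$ by $C\int_{B_{2R+2}}1_{near}\mathfrak m_A$. This contributes $C\mathcal D$.

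By Cauchy–Schwarz and (5.6), $|E_2|\le C\beta^{1/2}|E_2|^{5/8}$. Since also $|E_2|\le Ce_0$, we get $|E_2|\le Ce_0^{1/4}\beta$. ∎

**Lemma 5.3.** *Let $I$ be a time interval, $B\subset\mathbb R^3$ a ball of radius $r$, and $E$ a set of points. Suppose that each $z\in E$ has a set of velocities of $M_z/\rho(z)$-measure at least $\eta$ with the following property: during $I$, the line through $z$ stays in $B$, stays within depth $A$ of $z$, and carries $F\ge M_z(v)/2$. Then*
$$N(E)\le CA^2r^3/(\eta|I|).$$

*Proof.* On each line, let $G=\int\rho(z)M_z(v)\,ds$, integrated over the points $z\in E$ for which that line is admissible. The mass $G_0$ of $G$ is at least $\eta N(E)$. During $I$ we have $G\le4AF$. Put $\rho_G=\int G\,dv$. Then
$$\frac{|I|G_0^2}{|B|}\le\int_I\!\int\rho_G^2\le4A\int_I\!\int\rho\rho_G\le8A^2G_0.\qquad∎$$

### 5.3. Smoothed fields

We identify combinations of $1,v,|v|^2$ with vectors in $\mathbb R^5$. Fix the following:

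* a smooth compactly supported map $\mathbf u$, with $\mathbf u(V)=\log(M_V/M)$ for $d(V,1)\le2$;
* a smooth function $\tilde{\mathsf d}(V)\asymp\min(1,d(V,1))^2$, constant outside a compact set;
* a smooth function $\varphi_1\ge0$, positive exactly on $B_{10}$.

In a frame $g$, let $J(g)$ be the projection of $\mathbf u(U)$ on $\mathcal P$ in $L^2(\varphi_1dz')$. Let $\mathcal E(g)=\int\varphi_1\tilde{\mathsf d}(U)$. Moving $g$ differentiates only fixed smooth functions. So $J$ and $\mathcal E$ are smooth, with bounded derivatives in the frame $g$.

For a small constant $\mathcal E_0$, put
$$\mathcal G=\{g:\ J(g)|_{z'=0}=0,\ \mathcal E(g)<\mathcal E_0\}.$$
A point $z$ may carry several frames of $\mathcal G$, at different scales. Let $\chi=\chi(\mathcal E)$ be a smooth cutoff, equal to $1$ for $\mathcal E\le\mathcal E_0/4$ and to $0$ for $\mathcal E\ge\mathcal E_0/2$.

Let $e^{P(g)}$ be the global Maxwellian which equals $Me^{J(g)}$ in the frame $g$. Denote its parameters by $U_P$. In the frame $g\in\mathcal G$, set
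$$\varrho=\int_{B_{10}}\min(1,d(U,U_P))^2,\qquad\mathsf r=\int_{B_{10}}\big(\mathsf d^4+1_{near}(\kappa_{30}+\mathfrak m_{100})\big).$$
Let $\mathsf b$ be the measure of the pairs of near points of $B_{10}$ joined by a segment with $|v|\le1$ and depth greater than $50$.

**Lemma 5.4.**

(i) *$\mathcal G$ is locally a graph $(z,\bar U(z))$, and $d\bar N=\bar\rho^2dz$ is locally bounded on it. In the frame $g$, the derivative of $P(g)$ along $\mathcal G$ is $O(\sqrt\varrho)$.*

(ii) *Suppose $e(z)$ is small. In the frame of $z$, the elements $(z',V)\in\mathcal G$ with $z'\in B_5$ and $d(V,1)\le1$ form a single graph over $B_5$, on which $\chi=1$.*

(iii) *$|J|^4\le C\int_{B_{10}}\mathsf d^4\le Ce(z')$ for every near point $z'\in B_{10}$.*

(iv) *$\varrho\le C\big(|B_{10}\cap far|+\mathsf b+\int_{B_{10}}1_{near}\mathfrak m_{100}\big)\le C\mathsf r$.*

*In particular, $\int_{\mathcal G}\mathsf r\,d\bar N\le C(\mathcal K+\mathcal D)$.*

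*Proof.* If $U=U_{P(g_0)}$ on $B_{10}$, then $P(g)$ is stationary to all orders at $g_0$. The derivatives of $P$ are integrals of Lipschitz functions of $U$, so in general they are $O(\sqrt\varrho)$.

Now $\varrho$ is small when $\mathcal E_0$ is small. The equation defining $\mathcal G$ is $P(g)(z,\cdot)=\log M_V$. So (i) follows from the implicit function theorem. Part (ii) follows by comparison with the constant field $U=1$.

Constants belong to $\mathcal P$, and $J|_{z'=0}=0$. Hence $|\mathbf u(V)|\le C\|\mathbf u(U)-\mathbf u(V)\|_{L^2(B_{10})}$ for every $V$. Taking $V=U(z')$ gives (iii).

For (iv), consider on $L^2(B_{10};\mathbb R^5)$ the quadratic form
$$\iint1_{|v|\le1}|\mathbf w(z_1)(v)-\mathbf w(z_2)(v)|^2dz_1dz_2,\qquad v=\frac{x_1-x_2}{t_1-t_2}.$$
It is a coercive multiplication operator plus a Hilbert–Schmidt operator, and its null space is $\mathcal P$. So it controls the squared distance to $\mathcal P$. Apply it to $\mathbf u(U)$. Pairs of near points at depth at most $50$ are estimated by (5.5), and all other pairs by their measure. Finally, $\mathsf b\le C\int_{B_{10}}1_{near}\kappa_{30}$.

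The last assertion follows from (iii) and (5.2). ∎

Consider a global Maxwellian, and let $-\lambda/2$ be the coefficient of $|x-tv|^2$ in $P$. Then $c=c(t)$, and $\nabla u=\alpha I+\Xi$ with $\Xi$ antisymmetric. Put
$$G=c\nabla\log\rho,\qquad\Gamma=\lambda c^2,\qquad S=\alpha^2+|\Xi|^2,\qquad L=\log(\rho c^{-3}).$$
With $D_t=\partial_t+u\cdot\nabla$, the equation $XP=0$ gives
$$\begin{gathered}D_t\log\rho=-3\alpha,\quad D_tL=0,\quad D_tu=-cG,\quad c^2\nabla^2\log\rho=(\alpha^2-\Gamma)I+\Xi^T\Xi,\\ \dot\alpha=\Gamma-2\alpha^2,\quad\dot\Xi=-2\alpha\Xi,\quad\dot\Gamma=-2\alpha\Gamma,\quad D_t|G|^2=-4\alpha|G|^2.\end{gathered}\tag{5.7}$$

On $\mathcal G$, we define $\alpha,\Xi,G,\Gamma$ from $P(g)$, and under $\int d\bar N$ we evaluate them in the frame $g$. Then $|J|^2\asymp S+|G|^2+\Gamma^2$. By Lemma 5.4(i), the identities (5.7) hold along $\mathcal G$ up to $O(\sqrt\varrho)$.

**Lemma 5.5.** *If $0\le\mathsf W,\mathsf W'\le1$, then*
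$$\int\chi\big(S+\Gamma^2+|G|^4+\mathsf W'(L)|G|^2\big)d\bar N\le C\int(\varrho+1_{\chi\ne1})\,d\bar N.$$

*Proof.* Using the actual derivatives of $\bar u$, define the space-time current
$$j_0=(\operatorname{div}\bar u)(1,\bar u)-(0,D_t\bar u).$$
Its divergence is $(\operatorname{div}\bar u)^2-\operatorname{tr}(\nabla\bar u)^2$, which contains no second derivatives. In the frame $g$, (5.7) gives
$$\begin{aligned}\operatorname{div}j_0&=6\alpha^2+|\Xi|^2+O(\sqrt{S\varrho}+\varrho),\\ \operatorname{div}\big(\bar\rho^{-2}\alpha\Gamma(1,\bar u)\big)&=\Gamma^2+O\big(S+(|\alpha|+|\Gamma|)\sqrt\varrho\big),\\ \operatorname{div}\big(\bar\rho^{-2}|G|^2(0,\bar cG)\big)&=-2|G|^4+O\big(|G|^2(S+|\Gamma|+\sqrt\varrho)\big),\\ \operatorname{div}(\mathsf Wj_0)&=\mathsf W\operatorname{div}j_0+\mathsf W'\big(|G|^2+O(|J|\sqrt\varrho+\varrho)\big).\end{aligned}$$
After multiplication by $\chi$, these currents have compact support in $\mathcal G$. Integrate the four identities in turn. ∎

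### 5.4. Proof of Theorem 5.1

Suppose that $\mathcal D/\mathcal K\to0$ along a sequence. Divide all global integrals by $\mathcal K$, so that $\mathcal K=1$ and $\mathcal D\to0$. Note that $N\{e>e_0\}\le2/e_0$.

Call a flight *$R$-wild* if $|s|\rho(z)>R$ or $d(U(z),U(z'))>R$.

*Step 1: for each $A$,*
$$\lim_{R\to\infty}\limsup\pi_A(R\text{-wild})=0.\tag{5.8}$$

We first treat the flights with $|s|\max(\rho(z),\rho(z'))>R$. By reversal we may assume that $\rho(z)\le\rho(z')$ and $M_z(v)\asymp M_{z'}(v)$. We discard three classes of flights. Their measure is as small as we wish if we choose $e_0$ small, then $W$ large, then $\eta$ small.

(a) Flights that are $A$-long at an endpoint where $e\le e_0$. Their measure is small by Lemma 5.2, together with (5.4) for large velocities. For $R>4A$, the remaining flights have $e(z')>e_0$.

(b) Flights with $|v|>W$ in the frame of $z'$.

(c) Flights that do not *spread*. In the frame of $z$, consider the velocities $|v''|\le W$ for which the line through $z$ has depth at most $8A+1$, and carries $F\ge M/2$, up to the time of $z'$. The flight spreads if these velocities have $M$-measure at least $\eta$.

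To see that class (c) is small, suppose first that $e(z)\le e_0$. Then $|s|\le4A$ by (a), and the flight spreads because $\kappa$ and $\mathfrak m$ are small. Now let $e(z)>e_0$. The sets of velocities just defined decrease with $|s|$. The velocity of a flight belongs to its own set, unless $|v|>W$ or $F<M/2$ somewhere on it. So the velocities of the non-spreading flights from $z$ have measure at most $2\eta+Ce^{-W}+C\mathfrak m_A(z)$.

We count the remaining flights in the frame of $z'$. Let $(\rho,u,c)=U(z)$ and $w=(v-u)/c$. Then $\rho\le1$ and $c^3\asymp\rho M(w)$, so $c\langle w\rangle\le C$. The measure of the flights arriving at $z'$, per unit of $dN(z')$, is comparable with
$$\int M(w)(c|s|)^{-3}\,dN(z)=\iint\rho\,M_z(v)\,ds\,dv.$$
Fix $\Lambda$. The sources with $\rho|s|^3\le\Lambda^3$ contribute at most $C\Lambda^3/R^2$.

Sort the other sources dyadically by $M(w)\sim\iota$ and $|s|c\langle w\rangle\sim r$. Then $\Lambda\iota^{1/3}\lesssim r\lesssim|s|$. The lines spreading from one class stay within $Cr$ of $z'$ during a time interval of length $r/C$. By Lemma 5.3, the class has $N$-measure at most $Cr^2$. So it contributes at most $C\iota^{1/2}/r$.

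The sum over all classes is at most $C/\Lambda$. Let $R\to\infty$, then $\Lambda\to\infty$.

It remains to treat the flights with $|s|\max(\rho(z),\rho(z'))\le R_1$ whose endpoints are far from each other. By reversal, assume $\rho(z')\le\rho(z)$. By (5.4), those with $\rho(z')\le\rho(z)/\Lambda$ have measure at most $C_{R_1}/\Lambda$. Among the others, again by (5.4), we may discard those whose velocity is large in the frame of either endpoint. For the rest, $M_z(v)\asymp M_{z'}(v)$ forces $d(U(z),U(z'))$ to be bounded. This proves (5.8).

*Step 2: local limits.* Take any sequence of sets of frames whose $N$- or $\bar N$-measure is bounded below. By (5.2), Markov's inequality and a diagonal argument, we can choose *typical* frames in these sets. In a typical frame, each of countably many given measures whose total mass tends to zero also tends to zero on compact sets.

The same holds for families that are small in the iterated sense of (5.8). In the case of $N$, it also holds for the values at the origin of functions with small integral. We always include $\mathfrak m_AN$ and the wild flights among these.

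**Claim.** *In typical frames, along a subsequence, there are disjoint open time strips on each of which $U$ converges in measure to some $U_P$ with $\lambda\le0$. Each strip is a maximal strip on which its $e^P$ is a Maxwellian. Outside the strips, $U\to\infty$ in measure.*

Let $U$ be bounded on bounded sets of measure at least $c$. Most flights from these sets are not wild. So there is a set of pairs $(z,z')$, of measure at least $c$, on which $z,z',v,U(z),U(z')$ and $|t-t'|^{-1}$ are bounded. By (5.5), we may also assume that $\log M_z(v)-\log M_{z'}(v)\to0$ on it.

Five partners of $z$ with generic velocities determine $\log M_z$ by Cramer's rule. By Fubini's theorem, we can fix five partners that serve $z$ and five that serve $z'$, for a set of pairs whose measure is still bounded below. Pass to the limit in these ten points and their parameters. On that set of pairs,
$$\log M_z=P(z)+o(1),\qquad\log M_{z'}=P'(z')+o(1),$$
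where $P$ and $P'$ have rational coefficients.

The rational function $P(z,v)-P'(z',v)$, with $v=\frac{x-x'}{t-t'}$, is $o(1)$ on sets of measure at least $c$. So it vanishes identically. Letting $z'\to z$ gives $P=P'$, and then $XP=0$. We have found sets $E$ of measure at least $c$, lying in one strip of some $P\in\mathcal P$, on which $d(U,U_P)\to0$.

Fix a compact convex part of this strip, and let $E'$ be its subset where $d(U,U_P)\ge\eta$. The flights from $E$ to $E'$ have vanishing measure. Indeed, if such a flight is not wild, then (5.5) forces $\log M_{z'}(v)-P(z',v)\to0$. For $z'\in E'$, this holds only for a vanishing set of velocities.

Consequently, all but $o(1)$ of the segments from $E$ into the compact set have depth at most $2\int\rho_P\,ds+1$. By (5.5), they carry $F\ge e^P/2$. So $\rho\ge c$ outside a set of vanishing measure. Up to $o(1)$, the measure $|E'|$ is then bounded by that of the flights from $E$ to $E'$. Thus $U\to U_P$ in measure in the strip.

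Suppose that $\lambda>0$. Then the strip is unbounded, and $c\asymp|t|^{-1}$ at infinity. Along a line, $P$ is constant and $\nabla_vP$ is affine in $t$. Hence
$$\rho_P=(2\pi)^{3/2}c^3e^{P+c^2|\nabla_vP|^2/2}=O(|t|^{-3}).$$
The depth bound above is then independent of the length of the segment. This produces arbitrarily long flights, contrary to (5.8). So $\lambda\le0$.

Two strips that overlap have the same $P$ and coincide. The Claim follows by exhaustion.

*Step 3: $\int\varrho\,d\bar N\to0$.* Splitting the far points according to $\rho\le R$ or $\rho>R$, we bound $\mathsf b$ by $C_R|B_{10}\cap far|$ plus the measure of the wild flights from near points. By Lemma 5.4(iv) and (5.8), it is enough to show that $\int|B_{10}\cap far|\,d\bar N\to0$.

Frames in which half of the near points have $e\le e_0$ contribute $O(e_0^{1/4})+o(1)$, by Lemma 5.2 and (5.2).

The other frames have bounded total measure. Consider a typical sequence of them. Since $\mathcal E_0$ is small, some strip has $\mathsf d$ small on half of its intersection with $B_{10}$. By the Remez inequality, $P-\log M$ has small coefficients on that whole intersection. So the strip contains $B_{10}$, and $|B_{10}\cap far|\to0$.

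This argument also gives $\int_{|J|\ge\eta}\Gamma_+\,d\bar N\to0$ for each $\eta>0$.

*Step 4: a monotone current.* Put $k=(|G|^2+S+|\Gamma|)/\rho^2$. For a global Maxwellian, (5.7) gives
$$cG\cdot\nabla k\le-2|G|^4/\rho^2,\qquad|D_tk|\le C|\alpha|k,\qquad \operatorname{div}(cG)\ge S-3\Gamma_+.$$

Choose non-increasing cutoffs $\zeta_1(k)$ and $\zeta_2(k)$, equal to $1$ near $0$. Take $\zeta_2$ supported in $\{k\ll\mathcal E_0\}$ and equal to $1$ on the support of $\zeta_1$. Take $|k\zeta_1'|$ uniformly small. Let
$$j=\chi\big(\zeta_1j_0+(\zeta_2-\zeta_1)(0,\bar cG)\big).$$

Where $\zeta_2\ne0$ and $\chi\ne1$, we have $\varrho\ge c$. For a global Maxwellian, the derivatives of the cutoffs contribute $3\alpha D_t\zeta_1+cG\cdot\nabla\zeta_2$ to $\operatorname{div}j$. Hence, in the frame $g$,
$$\operatorname{div}j\ge\chi\big(\tfrac12\zeta_2S+2|\zeta_2'||G|^4\big)-C\varrho-C1_{\zeta_1\ne1}(\sqrt\varrho+\Gamma_+).$$
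The set $\{\zeta_1\ne1\}$ has bounded $\bar N$-measure, by Lemma 5.4(iii). Integrating and using Step 3, we get
$$\int\chi(\zeta_2S+|\zeta_2'||G|^4)\,d\bar N\to0.\tag{5.9}$$

*Step 5: conclusion.* Suppose that $N\{e>e_0\}\not\to0$ for some $e_0$. Take typical points of this set. Most flights from the origin are not wild, so the Claim gives at least one strip.

Assume that its $P$ is not constant in $z$. Since $\lambda\le0$, the function $\log\rho_P$ is a convex quadratic polynomial in $x$.

* If $S\ne0$ at some time, its Hessian is nonzero. Then $k\to0$ in some spatial direction, so $\zeta_2S>0$ on an open set.
* If $S\equiv0$, then $\Gamma=0$ and $G$ is a nonzero constant. So $k$ takes all positive values, and $|\zeta_2'||G|^4>0$ on an open set.

Since $U\to U_P$ in measure, $\mathcal G$ contains graphs converging to that of $U_P$ over this open set, with $\chi=1$. This contradicts (5.9) in a typical frame.

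So $U$ converges in measure, on all of $\mathbb R^4$, to a constant $V$. With (5.8), this gives $e\to0$ in measure.

By Lemma 5.2 and Fubini's theorem, for each $R$ the function
$$z\mapsto|\{z'\in B_1:\ e(z')\le e_1,\ R^{-1}\le d(U(z'),1)\le R\}|$$
has $N$-integral at most $C_Re_1^{1/4}+o(1)$. Since the origin is typical, this forces $V=1$. But then $e\to0$ at the origin, a contradiction.

Thus $N\{e>e_0\}\to0$ for every $e_0$. By Lemma 5.4(iii), $\bar N\{\chi\ne1\}\to0$. Lemma 5.5 and Step 3 now give $\int\chi|J|^4d\bar N\to0$. Finally, Lemma 5.4(ii) and the triangle inequality yield
$$1=\mathcal K\le CN\{e>e_0\}+C\int\chi(|J|^4+\varrho)\,d\bar N\to0.$$
This contradiction proves Theorem 5.1. ∎

## 6. Entropy production at large values

We keep the setting of Section 5 and add the following assumptions.

* In an open set $\mathcal O$, which is convex on the universal cover, $F$ satisfies (3.2) and $XF=Q-\sigma F$, with $0\le\sigma(z)\le C_0\rho$.
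* In $\mathcal O$, the Maxwellian $M_z$ is given by Lemma 4.1, and $\mathfrak m\ge\mathsf a+\sigma F$.
* $\mathcal D=|\mathfrak m|+\int_{\mathcal O}D$.
* Outside $\mathcal O$, we have $L\le L_0-20$.

Let $\psi=0$ on $(-\infty,L_0]$, and let $\psi''=a1_{(L_0,L_0+1/a)}$.

**Proposition 6.1.** *For every bounded Lipschitz function $\vartheta(z)\ge0$,*
$$\int_{\mathcal O}\vartheta\int Q\,\psi(\log F)\le o_a(1)\|\vartheta\|_\infty\mathcal D+C\|\nabla_z\vartheta\|_\infty\int_{\mathcal O}\int\langle v\rangle F1_{\log F\ge L_0-10}.$$

Put $\mathsf R=(\psi(L+\log M))^\perp$. It is radial, so it is orthogonal in $L^2(M)$ to all polynomials of degree at most three.

Below, $\mathsf w(L)$ denotes a smooth weight which may be enlarged a bounded number of times. It satisfies $0\le\mathsf w\le Ca$ and $\int\mathsf w\le C$, and it vanishes for $L\le L_0-3$. We have
$$|\mathsf R|+|\nabla_{L,v}\mathsf R|\le\mathsf w\langle v\rangle^6,\qquad\mathsf R\ge\mathsf R_-:=-\mathsf w\,e^{-|v|^2/8}.\tag{6.1}$$

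To check this, put $E=|v|^2/2$. The function $\psi(L+\log M)$ is a superposition of the functions $(\eta-E)_+$, so it suffices to prove (6.1) for each of them with weight $C\langle\eta\rangle^{-2}$. For bounded $\eta>0$, the projection of $(\eta-E)_+$ is $p_0-p_1E$ with $p_0\asymp p_1\asymp\eta^{5/2}$. For large $\eta$, $((\eta-E)_+)^\perp$ is $(E-\eta)_+$ minus an affine function of $E$ with coefficients $O(e^{-3\eta/4})$. Both cases give the bounds.

Set $\mathsf R_+=\mathsf R-\mathsf R_-\ge0$. Let $\mathcal G^*$ be the part of $\mathcal G$ where $L>L_0-3$. In its frames $B_5\subset\mathcal O$. Otherwise a half-space meeting $B_5$ would be far, contradicting $\mathcal E<\mathcal E_0$.

From now on we add $\Gamma^2$ to $\mathsf r$. Theorem 5.1 and Lemmas 5.4 and 5.5 give
$$\int(\mathsf r+\mathsf w|J|^2)\,d\bar N\le C\mathcal D,\qquad\text{hence}\qquad\int\mathsf w(\mathsf r+|J|\sqrt{\mathsf r})\,d\bar N\le C\sqrt a\,\mathcal D.\tag{6.2}$$

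### 6.1. Absorption of fast particles

In a frame of $\mathcal G^*$, let $\tau_{far}(z,v)$ be the depth contributed by far points to the forward segment from $z$ inside $B_1$. Put
$$\mathcal T=\int_{B_1}1_{near}\int\langle v\rangle^{14}\min(M,F+Q^+)\min(1,\tau_{far})\,dv\,dz.$$

**Lemma 6.2.** *$\int_{\mathcal G^*}\mathcal T\,d\bar N\le C\mathcal D$.*

*Proof.* Since $\mathcal T\le C$, we may restrict to frames with $\mathsf r\le\mathsf r_0$, a small constant. Decompose dyadically, $\langle v\rangle\sim W$, grouping the bounded velocities together. Put $\Lambda=\exp(W^{15})$ and $K=\Lambda^{200}$. We split $\tau_{far}$ according to $\rho\le K$ or $\rho>K$.

*Densities at most $K$.* Let $\nu_0=\rho1_{far}1_{\rho\le K}1_{B_1}$. For fixed $v$, let $\nu=\nu_0/\max(1,\mathsf P_v\nu_0)$. Its mass is $|\nu|=\int\min(1,\mathsf P_v\nu_0)$.

Since $\mathsf P_v\nu\le1$, a ball of radius $r$ has $\nu$-mass at most $C\min(W^3r^3,Kr^4)$. So the right side of (5.6) is at most $CW^3|\nu|\log K$. By Cauchy–Schwarz,
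$$|\nu|\le CW^3\log K\int_{|v''|\le1}\int\min(1,\mathsf P_{v''}\nu_0)\le CW^{18}\mathsf r.$$
The last step uses $\kappa_{30}$ at the near points of each line. The factor $M$ makes the sum over $W$ converge.

*Densities above $K$.* Bound this part of $\min(1,\tau_{far})$ by $\int\rho1_{\rho>K}1_{\tau\le4}\,ds$. By Fubini's theorem, its contribution is at most
$$CW^{14}\iint\rho(z')I(z',v)\,dv\,dz',\qquad I=\int\rho\min(\rho c^{-3},F+Q^+/\rho)\,ds.$$
The last integral runs over sources $z$ that lie within depth $4$ before $z'$. Each source is a near point of a frame as above, and satisfies $\rho(z)\le2\rho(z')/K$.

Since $XF\ge Q^+-C\rho F$, we have $I\le CF(z',v)$. We show that the double integral is at most $C\mathcal D/\log\Lambda$. Summation over $W$ then completes the proof.

Sources with $Q^+\ge\Lambda\rho F$ contribute at most $C\mathcal D/\log\Lambda$. This is because $\int(Q^+-\rho F)\log(Q^+/\rho F)\,dv\le4D$, by convexity. For the other sources we work in the frame of $z'$, and there are four cases.

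1. *$|s|\le16$.* Then $I\le C\Lambda K^{-1}F(z',v)\int_{|s|\le16}1_{far}$. By (5.4) and $F\le2M+2(\phi-m)^2$, the contribution is at most $C\Lambda K^{-1}\mathcal D$. In the remaining cases $(z',v)$ is $4$-long.

2. *$|v|\ge\Lambda$.* Use Lemma 4.2 where $F\ge\Lambda M$, and (5.4) where $F<\Lambda M$.

3. *$|v|<\Lambda$ and $\rho c^{-3}\le\Lambda^{-8}$.* Then $I\le C\Lambda^{-8}$, and (5.4) gives $C\mathcal D/\Lambda$.

4. *$|v|<\Lambda$ and $\rho c^{-3}>\Lambda^{-8}$.* Then $c\le2\Lambda^{-64}$.

To treat case 4, fix a point $z''$ and dyadic values of $\rho$ and $c$. Consider frames of this class whose $B_1$ contains $z''$, and whose velocities $|u|\le2\Lambda$ are $Cc$-separated.

As $\mathsf r\le\mathsf r_0$, each such frame contains a set of near points of $N$-measure $\gtrsim c^3\rho^{-2}$, lying in $-3\le s\le-2$, whose lines spread up to the time of $z''$. These sets are disjoint. Apply Lemma 5.3 with radius $Cc/\rho$ and duration $c/(\rho\Lambda)$. It shows that there are at most $C\Lambda/c$ such frames.

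For each $c$ there are at most $C\log(1/c)$ values of $\rho$. So the velocities of case 4 that pass through $z''$ lie in a union $A(z'')$ of balls with
$$\sum r_i^2\le C\Lambda^3\sum_c c\log(1/c)\le C\Lambda^{-50}.$$
Where $F\ge\Lambda M$, Lemma 4.2 applies to $A(z')$.

Where $F<\Lambda M$, we bound the measure of the pairs $(z',v)$ concerned. Use frames with a fixed parameter $V$ close to $U(z')$, as in (5.3). For such a pair, $\mathsf f_V(z')\ge\frac12$. On half of the preceding segment of duration $16$, we have $\mathsf f_V(z'')=0$ and $v\in A(z')\cap A(z'')$.

Within a cube $B$ of side $C\Lambda$, the measure of these configurations is therefore at most
$$C\Lambda^{-50}\min\big(|B\cap\{\mathsf f_V\ge\tfrac12\}|,\,|B\cap\{\mathsf f_V=0\}|\big)\le\frac{C\Lambda^{-50}}{|B|}\iint_{B\times B}|\mathsf f_V(z_1)-\mathsf f_V(z_2)|^4.$$
Average over the position of $B$, integrate in $V$, and use (5.3). The measure of the pairs is at most $C\Lambda^{-46}\mathcal K$. Since $I\le C\Lambda$ on them, this is enough. ∎

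### 6.2. The corrector

Fix an even smooth function $\varphi\ge0$, supported in $B_1$, with $\int\varphi=1$. Let $\beta_+$ be smooth and concave, equal to $y$ on $[0,1]$ and constant for $y\ge2$. Let $\beta_-$ be smooth, equal to $y$ on $[\frac12,2]$ and locally constant outside $[\frac14,4]$. In a frame $g$, put
$$\mathcal Y=\mathsf R_+m\,\beta_+(\phi)+\mathsf R_-M\beta_-(\phi/m).$$

**Lemma 6.3.** *In a frame of $\mathcal G^*$,*
$$\iint\varphi1_{near}\,\mathsf R\,m\,\mathsf s\,dv\,dz\le-\iint(X\varphi)\,\mathcal Y\,dv\,dz+\mathsf w(\mathsf r+\mathcal T).$$

*Proof.* On each line,
$$X\phi=\mathsf s+\frac{\mathsf a}{2\phi}-\frac\sigma2\phi\ge-C_1\rho\phi.$$
By (2.1), the integrals of $\|\mathsf s\|_2^2$, $\|\phi-m_z\|_2^2$ and $\sigma$ over the near points of $B_2$ are at most $C\mathsf r$.

*The part $\mathsf R_+$.* Put $\beta=\beta_+(\phi)$ and $p=\exp(-C_1\tau_{far})$. By concavity, $X(p\beta)\ge0$ at far points. At near points, $X(p\beta)\ge p\beta_+'(\phi)(\mathsf s-\sigma\phi/2)$. Hence, on each line,
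$$\int\varphi1_{near}\mathsf s\le-\int\beta X\varphi+\int(1-p)\big(\beta|X\varphi|+\varphi1_{near}\mathsf s_+\big)+\int\varphi1_{near}\big(|\mathsf s|1_{\phi>1}+\sigma\phi\big).$$
Multiply by $\mathsf R_+m$ and integrate over lines. The last term gives at most $\mathsf w\mathsf r$.

In the middle term, the points with $\mathsf d\ge\langle v\rangle^{-2}$ have measure at most $\langle v\rangle^8\mathsf r$. They also give at most $\mathsf w\mathsf r$.

At the other points $m_z\asymp m$. For every $y\ge0$,
$$\langle v\rangle^7my\le C(y-m_z)^2+C\langle v\rangle^{14}\min(y^2,M).$$
To see this, compare $y$ with $\langle v\rangle^{\pm7}m$. Apply the inequality to $y=\phi$ and to $y=\phi+\mathsf s/\rho$, and use (2.1). This bounds the middle term by $\mathsf w(\mathsf r+\mathcal T)$.

*The part $\mathsf R_-$.* Here $\langle v\rangle e^{-|v|^2/8}M\le CM_z$ at near points. A line meeting $B_1$ spends time at least $c/\langle v\rangle$ in $B_2$. Discard it if half of that time is far, or if the far points there have depth greater than $1$.

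The discarded lines have measure at most $C\mathsf r$ for the weight $e^{-|v|^2/8}M$. Their contribution to both sides is at most $\mathsf w\mathsf r$, by Cauchy–Schwarz.

On the other lines, put $\beta=m\beta_-(\phi/m)$. Then
$$m|X\beta-1_{near}\mathsf s|\le C(\mathsf a+\sigma F)+CM\rho1_{far}+C1_{near}\big(\mathsf s^2+M1_{\phi/m\notin[1/2,2]}\big).$$
The first two terms are bounded by averaging $\mathfrak m_{100}$ and $\kappa_{30}$ over the near points of the line, together with the measure of the far set. The total is at most $\mathsf w\mathsf r$. ∎

*Proof of Proposition 6.1.* In the frame of $z\in\mathcal O$, let $\ell(z)=\int\mathsf Rm\mathsf s\,dv$. By Proposition 4.3, it suffices to bound $\int\vartheta\ell\,dN$. We may assume $\|\vartheta\|_\infty=1$.

Define $Y(g)=(Y_0,Y')=\iint\varphi\,\hat v\,\mathcal Y\,dv\,dz$ in the frame $g=(z,V)$. We claim that, on $\mathcal G^*$,
$$|Y|+|\partial_VY|\le\mathsf w\sqrt{\mathsf r}.\tag{6.3}$$

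Both quantities are sums of integrals of an *even* function of $z$ against a function of $(\phi,v)$. The latter is bounded and Lipschitz in $\phi$, with constant $\mathsf w\langle v\rangle^Cm$.

Far points contribute at most $\mathsf w\mathsf r$. Replacing $\phi$ by $m_z$ at near points costs at most $\mathsf w\sqrt{\mathsf r}$. Now expand in $\mathbf u(U)$, and consider the three terms.

* The quadratic remainder is at most $\mathsf w\int\mathsf d^2\le\mathsf w\sqrt{\mathsf r}$.
* The linear term sees only the even part of $\mathbf u(U)=J+O(\sqrt\varrho)$. Since $J$ vanishes at the origin, its even part is $O(|\Gamma|)$.
* The constant term is the value of $Y$ or $\partial_VY$ for $F=M$. It vanishes because $\mathsf R$ is orthogonal to cubic polynomials.

This proves (6.3).

Let $\mathbf Y=\bar\rho(Y_0,\bar uY_0+\bar cY')$ be the corresponding current on $\mathcal G$. In the frame $g$, we have $|\nabla\bar U|\le C(|J|+\sqrt{\mathsf r})$. So (6.3) gives
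$$\operatorname{div}\mathbf Y=-\iint(X\varphi)\mathcal Y+O\big(\mathsf w(\mathsf r+|J|\sqrt{\mathsf r})\big).$$

Let $\bar\vartheta(g)=\int\varphi\vartheta$. Its derivatives are bounded by $C\operatorname{osc}_{B_1}\vartheta$. Now use $\int\operatorname{div}(\chi\bar\vartheta\mathbf Y)=0$, Lemmas 6.2 and 6.3, and (6.2). We obtain
$$\int\chi\Big(\iint\varphi\vartheta1_{near}\mathsf Rm\mathsf s\Big)d\bar N\le C\sqrt a\,\mathcal D+\int\mathsf w\sqrt{\mathsf r}\,\operatorname{osc}_{B_1}\vartheta\,d\bar N.\tag{6.4}$$

In the last integral, the frames with $\mathsf r\ge\mathsf r_0$ give at most $Ca\mathcal D$. In the other frames, $F\ge M/2$ on most of $B_1\times\{|v|\le1\}$. In the original variables this means $\log F\ge L_0-10$ there. Also,
$$\operatorname{osc}_{B_1}\vartheta\le C\|\nabla\vartheta\|_\infty(1+|\bar u|+\bar c)/\bar\rho.$$
By (5.2), these frames give at most the last term in the proposition.

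It remains to compare the left side of (6.4) with $\int\vartheta\ell\,dN$. At a near point, the linear functionals $\int\mathsf Rm\mathsf s$ computed in the frame $g$ and in the frame of $z$ differ by at most $\mathsf w\,\mathsf d\,\|\mathsf s\|_2$, apart from the factor $\rho^2$. Moreover,
$$\int_{B_2}1_{near}\,\mathsf d\,\|\mathsf s\|_2\le C(|J|+\sqrt{\mathsf r})\sqrt{\mathsf r}.\tag{6.5}$$
So, up to $C\sqrt a\,\mathcal D$, the left side of (6.4) equals $\int\vartheta\ell\,\mathsf p\,dN$, where
$$\mathsf p(z)=\int\chi\,\varphi(g^{-1}z)1_{near}\,\frac{d\bar N(g)}{\varpi(g)}\le C.$$

If $e(z)\le e_0$, with $e_0$ a small constant, the frames in this integral form the single graph of Lemma 5.4(ii). The integral would equal $1$ if $\bar U$ were the constant $U(z)$. So $|\mathsf p-1|$ is bounded by the average of $d(\bar U,U(z))$ over this graph. The resulting error is again controlled by (6.5) and (6.2).

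Finally, $N\{e>e_0\}\le C\mathcal D$ and $\int\ell^2dN\le Ca^2\mathcal D$. So the points with $e>e_0$ contribute at most $Ca\mathcal D$. ∎

## 7. Proof of Theorem 2.2

Let $F=F^n$ and $\mathcal O=(0,T)\times\Omega$. Extend $(\rho^E,u^E,\theta)$ to a Lipschitz field which is constant outside a compact set, with the same bounds on $\rho^E$ and $\theta$. Set $F=\mathcal M$ outside $\mathcal O$.

Take $L_0=20+\sup\log(\rho^E\theta^{-3/2})$ and $\vartheta=\sup\theta-\theta$. Put
$$\mathcal A=H(T)+B_+(T)+\frac1\epsilon\int_{\mathcal O}(D+\sigma\rho),\qquad\mathcal A_0=H(0)+B_-(T)+\epsilon.$$

*Step 1: the hypotheses of Section 6.* Rescale $z$ by $\epsilon$, so that the Knudsen number becomes $1$. Let $\mathfrak m$ be a large multiple of the sum of three measures:

* $\mathsf a+\sigma F+\rho(\phi-m_z)^2$ in $\mathcal O$;
* $|X\sqrt{\mathcal M}|^2$ outside $\mathcal O$;
* point masses $(\phi-\sqrt{\mathcal M})^2$ where a line enters or leaves $\mathcal O$. By convexity there are at most two on each line.

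On a segment in $\mathcal O$, put $k^2=\int(\mathsf a+\sigma F)\,ds$. By (2.1),
$$\Big|X\sqrt{F+k^2}\Big|\le\frac{\mathsf a+\sigma F}{2k}+\sqrt{\rho\mathsf a}.$$
Integrating gives (5.1) on this segment. Outside $\mathcal O$, (5.1) follows from Cauchy–Schwarz.

By Lemma 4.1, $\mathcal D\le C\epsilon^{-3}(\mathcal A+\mathcal A_0)$. The qualitative assumptions on $U$ follow from (3.2) and Lemma 4.1.

Write $h=h(F|\mathcal M)$. Where $\log F\ge L_0-10$, we have $\langle v\rangle F\le Ch$. In the original variables, Proposition 6.1 thus reads
$$\frac1\epsilon\int_{\mathcal O}\vartheta\int Q\,\psi(\log F)\le o_a(1)(\mathcal A+\mathcal A_0)+C\int_0^TH.\tag{7.1}$$

*Step 2: the weighted entropy.* Let $\Phi(F)=\int_0^F\psi(\log y)\,dy$. Then $0\le\Phi\le h$. So $\theta h+\vartheta\Phi\asymp h$, with constants independent of $a$. We have
$$X(\theta h+\vartheta\Phi)=\big(\theta\log(F/\mathcal M)+\vartheta\psi(\log F)\big)XF+\mathfrak r,$$
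$$\mathfrak r=(h-\Phi)X\theta-\theta(F-\mathcal M)X\log\mathcal M.$$
For large $n$, the term $\sigma F$ has a good sign, by Jensen's inequality. Integrating and using (7.1), we can fix $a$ so small that
$$\mathcal A\le C\mathcal A_0+C\int_0^TH+C\int_{\mathcal O}\Big|\int\mathfrak r\,dv\Big|.\tag{7.2}$$

*Step 3: the remainder.* Put $\mathsf h=\int h\,dv$. We claim that
$$\Big|\int\mathfrak r\,dv\Big|\le C(\mathsf h+\sqrt D).\tag{7.3}$$
The remainder can be rewritten as
$$\mathfrak r=(F\log F-\Phi-F+\mathcal M)X\theta-F\,X(\theta\log\mathcal M)+\theta X\mathcal M.$$
The coefficient of $|v|^2$ in $\theta\log\mathcal M$ is constant, so $X(\theta\log\mathcal M)=O(\langle v\rangle^2)$. Also $F\log F-\Phi\le C_aF$, because $\psi'=1$ for large arguments. Hence
$$|\mathfrak r|\le C(\langle v\rangle^2F+e^{-2|v|}).$$
By Young's inequality, $\int_{|v|>W}|\mathfrak r|\le C(\mathsf h+e^{-W})$ for every $W\ge0$. This proves (7.3) unless $\mathsf h$ is small.

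If $\mathsf h$ is small, take $W=\log(1/\mathsf h)$ and $f=\phi-\sqrt{\mathcal M}$. Since $0\le h-\Phi\le C\langle v\rangle^2f^2$,
$$\mathfrak r=-2\theta\sqrt{\mathcal M}\,f\,X\log\mathcal M+O(\langle v\rangle^3f^2).$$
Write $f=\sqrt{\mathcal M}\,p+f^\perp$, where $p$ is a collision invariant and $f^\perp$ is orthogonal to all functions of this form. Then $|p|\le C\sqrt{\mathsf h}\langle v\rangle^2$. By (4.1),
$$\|f^\perp\|_2\le C\min(\sqrt{\mathsf h},\,\sqrt D+\mathsf h).$$
By the Euler system, $p$ does not contribute to the linear term. That term is therefore $O(\sqrt D+\mathsf h)$. On $|v|\le W$, the quadratic term is at most $C\mathsf h+CW^3\sqrt{\mathsf h}(\sqrt D+\mathsf h)$. This proves (7.3).

*Step 4: conclusion.* Insert (7.3) in (7.2), and use $C\sqrt D\le D/(2\epsilon)+C'\epsilon$. We get
$$\mathcal A\le C\mathcal A_0+C\int_0^TH\qquad\text{for all }T\le T^*.$$
Gronwall's lemma gives (2.2) for $F^n$, uniformly in $n$. By Section 3, (2.2) holds for $F_\epsilon$.

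The convergence statement follows from the weighted Csiszár–Kullback inequality $\iint\langle v\rangle^2|F-\mathcal M|\le C(\sqrt H+H)$. ∎
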